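\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\cL}{\mathcal L}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\begin{document}

\title{Stripes minimise small differences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Optimal colourings, stripe formation, Ohta--Kawasaki energy, dipolar Ising model}
\subjclass[2020]{49Q20 (primary), 05C35, 28A75, 82B20 (secondary)}

\begin{abstract}
Colour $\RR^d$, where $d\le 7$, periodically with two colours whose interface has
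area at most $1/t$ per unit volume, and give each monochromatic pair $(x,y)$ the
weight $f(|x-y|^2)$, where $f$ is completely monotone. We prove that the weight per
unit volume is least for parallel stripes of width $t$, and only for them. In
particular, lamellae minimise the sharp interface Ohta--Kawasaki energy at volume
fraction $\frac12$ in the plane and in space. We obtain a similar result for $\ZZ^d$
in every dimension. It shows that stripes of any given width $t\ge 2$ are the ground
states of the planar dipolar Ising model for an open interval of couplings.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Colouring}
Suppose that a circle of length $L\ge 1$ is coloured red and blue in a measurable way.
Antoniuk and Reiher~\cite{AR} proved that the monochromatic pairs $(x,y)$ with
$x\le y\le x+1$ form a set of measure at least $(\sqrt2-1)L$. For suitable $L$ this
is attained when the colours alternate along arcs of length $1/\sqrt2$. (They allow
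any number of colours. For two colours the same constant occurs in work of D\k{e}bski,
Lonc, and Rz\k{a}\.zewski~\cite{DLR} on cuts in powers of cycles.) So a repulsion
between equal colours suffices to create a periodic pattern. We ask whether this also
happens in higher dimensions. There the analogous pattern consists of stripes, and it
has to single out a direction although the problem is invariant under rotations.

Call a measurable set $A\subseteq\RR^d$ \emph{periodic} if it is invariant under some
lattice $\Lambda$ of full rank, and view it as a subset of the torus
$\TT=\RR^d/\Lambda$. We write $\lambda$ for the Lebesgue measure and identify sets that
differ by a null set. Let $u_A$ be $1$ on $A$ and $-1$ elsewhere, and put
\[
  c_A(z)=\frac1{\lambda(\TT)}\int_\TT u_A(x)u_A(x+z)\,\dd x\,.
\]
A random pair with difference $z$ is monochromatic with probability $\frac12(1+c_A(z))$.
Hence, for an integrable weight $K\ge0$, minimising the weight of the monochromatic
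pairs is the same as minimising
\[
  E_K(A)=\int_{\RR^d}K(z)c_A(z)\,\dd z\,.
\]
The problem on the circle is the case where $d=1$ and $K$ is the indicator function
of~$[0,1]$.

We shall replace the sharp cut-off by a gradual one. Call $K$ \emph{completely monotone}
if $K(z)=f(|z|^2)$ for a function $f\ne 0$ with $(-1)^nf^{(n)}\ge0$ on $(0,\infty)$ for
all $n\ge 0$. Integrable examples are the Gaussians, the power laws
$(1+|z|^2)^{-\alpha/2}$ with $\alpha>d$, the screened Coulomb potential $e^{-|z|}/|z|$
in space, and the planar weight $|z|^{-1}-(|z|^2+h^2)^{-1/2}$, which describes the stray
field of a magnetic film of thickness $h$. For such weights it pays to mix the colours
ever more finely, and so one has to limit the interface. Let $p(A)$ be the perimeter of
$A$ in $\TT$, in the sense of De Giorgi~\cite{AFP}, divided by $\lambda(\TT)$. Neither
$c_A$ nor $p(A)$ depends on the choice of $\Lambda$.

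For example, the set
\[
  S_t=\bigl\{x\in\RR^d\colon \lfloor x_1/t\rfloor \text{ is even}\bigr\}
\]
has $p(S_t)=1/t$. We say that the sets congruent to $S_t$ are \emph{striped with
width~$t$}. Our first result states that they are optimal for all of the above weights
simultaneously.

\begin{theorem}\label{thm:main}
Let $d\le7$, let $K$ be integrable and completely monotone, and let $t>0$. Every
periodic set $A\subseteq\RR^d$ with $p(A)\le 1/t$ satisfies
\[
  E_K(A)\ge E_K(S_t)\,.
\]
Equality holds if and only if $A$ is striped with width $t$.
\end{theorem}

It follows that for every $J>0$ the functional $Jp(A)+E_K(A)$ has a minimiser among the
periodic sets, and that each minimiser is striped, empty, or equal to $\RR^d$. Indeed,
$J/t+E_K(S_t)$ is continuous in $t$, tends to infinity as $t\to0$, and tends to
$E_K(\varnothing)$ as $t\to\infty$.

Such functionals are the standard model for the stripes seen in many
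materials~\cite{SA}, and proving that their minimisers are striped is a long-standing
problem. On the line one can use reflection positivity, as done by Giuliani, Lebowitz,
and Lieb~\cite{GLL}. In higher dimensions the closest results we know concern rapidly
decaying weights and values of $J$ just below the point where the empty set becomes
optimal. In this regime Goldman and Runa~\cite{GR} and Daneri and Runa~\cite{DR19}
treated anisotropic models. Later Daneri and Runa~\cite{DR24} established stripe
formation for isotropic power laws with exponent at least $d+3$, in every dimension.

\subsection{The Coulomb weight}
The best known case of the problem comes from the theory of diblock copolymers of Ohta
and Kawasaki~\cite{OK}. If $\lambda(A)=\frac12\lambda(\TT)$, then $-\Delta v=u_A$ has a
periodic solution, and we set
\[
  C(A)=\frac1{\lambda(\TT)}\int_\TT|\nabla v|^2\,.
\]
On striped sets $|\nabla v|$ is the distance to the middle of the stripe, whence
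$C(S_t)=t^2/12$. The sharp interface Ohta--Kawasaki energy is $p(A)+\gamma C(A)$, where
$\gamma>0$, and its minimisers at volume fraction $\frac12$ have long been expected to
be striped, or \emph{lamellar}. This was known on the line~\cite{Mu,RW}, on thin
domains~\cite{MS}, and for small $\gamma$ on a fixed torus~\cite{ST,AFM}. On large
domains Alberti, Choksi, and Otto~\cite{ACO} showed that minimisers distribute their
energy uniformly.

\begin{theorem}\label{thm:OK}
If $d\le 7$ and the periodic set $A\subseteq\RR^d$ satisfies
$\lambda(A)=\frac12\lambda(\TT)$, then
\[
  p(A)^2\,C(A)\ge\frac1{12}\,,
\]
with equality exactly for the striped sets. Consequently
$p(A)+\gamma C(A)\ge\frac32(\gamma/6)^{1/3}$, with equality if and only if $A$ is
striped with width $(6/\gamma)^{1/3}$.
\end{theorem}

Thus on every torus that carries lamellae of this width, they are the only minimisers.
Moreover, the minimum energy on $\RR^d/L\ZZ^d$ tends to $\frac32(\gamma/6)^{1/3}$ as
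$L\to\infty$. By reflection, the lower bound also holds in boxes with Neumann boundary
conditions.

\subsection{The discrete problem}
For a periodic colouring $u\colon\ZZ^d\to\{-1,1\}$ let $c_u(z)$ be the mean value of
$u(x)u(x+z)$, let $p(u)$ be the number of bichromatic edges of the grid per vertex, and
put
\[
  E_K(u)=\sum_{z\in\ZZ^d\smallsetminus\{0\}}K(z)c_u(z)\,.
\]
We call $u$ \emph{striped with width $t$} if $u(x)=(-1)^{\lfloor(x_i-b)/t\rfloor}$ for
some coordinate $i$ and some integer $b$. Here no restriction on the dimension is
needed.

\begin{theorem}\label{thm:grid}
Let $d\ge1$ and let $K$ be completely monotone and summable over
$\ZZ^d\smallsetminus\{0\}$. For every integer $t\ge2$ there is a nonempty open interval
$I_t\subseteq(0,\infty)$ such that for all $J\in I_t$ the periodic colourings minimising
$Jp(u)+E_K(u)$ are exactly those that are striped with width $t$. In particular, they
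are the only minimisers of $E_K(u)$ subject to $p(u)\le 1/t$.
\end{theorem}

Up to normalisation, $Jp(u)+E_K(u)$ is the energy per site of an Ising model with
ferromagnetic coupling between neighbours and an antiferromagnetic interaction $K$. For
$K(z)=|z|^{-\alpha}$, striped ground states were found for all $J$ slightly below the
ferromagnetic transition by Giuliani and Seiringer~\cite{GS} if $\alpha>2d$, and by
Daneri and Runa~\cite{DR19} if $\alpha\ge d+2$. In the dipolar case $d=2$, $\alpha=3$
stripes are conjectured for all large $J$, and Fermi and Giuliani~\cite{FG} confirmed
this within the class of colourings with straight interfaces. Theorem~\ref{thm:grid}
covers every $\alpha>d$ and all competitors, but it leaves gaps between the
intervals~$I_t$.

\subsection{Gaussian weights}
The first two theorems have a common source. Given a periodic set $A$, let
$\Lambda^*=\{\xi\colon \xi\cdot\Lambda\subseteq2\pi\ZZ\}$ and write
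$u_A(x)=\sum_{\xi\in\Lambda^*}\hat u_A(\xi)e^{i\xi\cdot x}$. The numbers
$m(\xi)=|\hat u_A(\xi)|^2$ satisfy
\begin{equation}\label{eq:fourier}
  \sum_\xi m(\xi)=1\qquad\text{and}\qquad c_A(z)=\sum_\xi m(\xi)\cos(\xi\cdot z)\,.
\end{equation}
For $\tau>0$ we put
\[
  G_\tau(A)=(2\pi\tau)^{-d/2}\int_{\RR^d}e^{-|z|^2/2\tau}c_A(z)\,\dd z
  =\sum_\xi m(\xi)e^{-\tau|\xi|^2/2}\,.
\]

\begin{theorem}\label{thm:gauss}
If $d\le7$, $t,\tau>0$, and the periodic set $A\subseteq\RR^d$ satisfies $p(A)\le1/t$,
then $G_\tau(A)\ge G_\tau(S_t)$. Equality holds if and only if $A$ is striped with
width $t$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:OK} assuming
Theorem~\ref{thm:gauss}]
By Bernstein's theorem, a completely monotone weight has the form
\begin{equation}\label{eq:bernstein}
  K(z)=\int e^{-a|z|^2}\,\dd\nu(a)
\end{equation}
for a nonzero measure $\nu$ on $[0,\infty)$. If $K$ is integrable, then $\nu$ has no atom
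at $0$, and $E_K$ is the integral of $G_\tau$ against a finite nonzero measure on
$(0,\infty)$. This gives Theorem~\ref{thm:main}.

In Theorem~\ref{thm:OK} we may suppose that $p(A)$ is finite, and it is positive because
$\TT$ is connected. Since $m(0)=0$, we have
\[
  C(A)=\sum_{\xi\ne0}\frac{m(\xi)}{|\xi|^2}=\frac12\int_0^\infty G_\tau(A)\,\dd\tau\,.
\]
So for $t=1/p(A)$ we get $C(A)\ge C(S_t)=t^2/12$, with equality only if $A$ is striped.
Finally, $1/t+\gamma t^2/12$ has its unique minimum at $t=(6/\gamma)^{1/3}$.
\end{proof}

Our method is a linear programming bound modelled on the work of Cohn and
Kumar~\cite{CK} on universally optimal point configurations, with the perimeter in the
role of the density. In Fourier space we bound the weight from below by one that is
supported in a ball of radius $t$. On that ball the perimeter controls $c_A$, and stripes
lose nothing in either step.

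\subsection*{Organisation}
Sections~\ref{sec:prelim} and~\ref{sec:proof} contain the proof of
Theorem~\ref{thm:gauss}. We prove Theorem~\ref{thm:grid} in Section~\ref{sec:grid} and
list some open problems in Section~\ref{sec:conc}.

\section{Preliminaries}\label{sec:prelim}

In this and the next section $A$ is a periodic set of finite perimeter, and we write
$u=u_A$ and $p=p(A)$. Let $\omega$ be a uniformly random unit vector in $\RR^d$ and set
\[
  \bar c(r)=\EE\,c_A(r\omega)\qquad\text{and}\qquad\kappa_d=\EE|\omega_1|\,.
\]
The density of $\omega_1$ on $[-1,1]$ is $\frac12$ for $d=3$ and $\frac{15}{16}(1-x^2)^2$
for $d=7$, so that $\kappa_3=\frac12$ and $\kappa_7=\frac5{16}$.

The continuous function
\[
  \varrho(z)=\frac{1-c_A(z)}2=\frac{\lambda(A\triangle(A+z))}{\lambda(\TT)}
\]
is even and satisfies $\varrho(z+z')\le\varrho(z)+\varrho(z')$. Write the distributional
gradient of $1_A$ as $\mathbf n\,|D1_A|$ with $|\mathbf n|=1$, and put
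$V(z)=\lambda(\TT)^{-1}\int_\TT|z\cdot\mathbf n|\,\dd|D1_A|$. Applying the inequality
$\|g(\cdot+z)-g\|_1\le\|z\cdot\nabla g\|_1$ to mollifications $g$ of $1_A$ we obtain
\begin{equation}\label{eq:V}
  \varrho(z)\le V(z)\,,\qquad\text{and clearly}\qquad \EE\,V(\omega)=\kappa_dp\,.
\end{equation}
This has the following well-known consequence (see, e.g.,~\cite{Gal}).

\begin{lemma}\label{lem:lip}
The function $\bar c$ is $2\kappa_dp$-Lipschitz on $[0,\infty)$, and $\bar c(0)=1$.
\end{lemma}

\begin{proof}
We have $|\varrho(r\omega)-\varrho(r'\omega)|\le\varrho((r-r')\omega)\le|r-r'|V(\omega)$.
Now take expectations.
\end{proof}

The next lemma will settle the cases of equality.

\begin{lemma}\label{lem:rigid}
If $p=1$ and $\bar c(1)=1-2\kappa_d$, then $A$ is striped with width $1$.
\end{lemma}

\begin{proof}
By~\eqref{eq:V} and continuity, $\varrho(e)=V(e)$ holds for all unit vectors $e$. For
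$r\in[0,1]$ the chain $V(e)=\varrho(e)\le\varrho(re)+\varrho((1-r)e)\le V(e)$ then forces
$\varrho(re)=rV(e)$. Hence $\varrho(\theta z)+\varrho((1-\theta)z)-\varrho(z)=0$ whenever
$|z|\le1$ and $\theta\in(0,1)$. The left side is twice the density of the points $w$ with
\begin{equation}\label{eq:alt}
  u(w-\theta z)=u(w+(1-\theta)z)\ne u(w)\,.
\end{equation}
So for each $\theta$, the pairs $(w,z)$ satisfying $|z|\le 1$ and~\eqref{eq:alt} form a
null set.

Let $A^+$ and $A^-$ be the sets of Lebesgue density points of $A$ and of its complement.

\begin{claim}
If $x,y\in A^+$ and $|x-y|<1$, then $A^+$ contains the segment from $x$ to $y$. The same
holds for $A^-$.
\end{claim}

\begin{proof}
Fix $\theta\in(0,1)$ and $w_0=x+\theta(y-x)$, and let $\varepsilon>0$ be small. For
$|w-w_0|<\varepsilon$ and $|z-(y-x)|<\varepsilon$ the points $w-\theta z$ and
$w+(1-\theta)z$ are within $2\varepsilon$ of $x$ and $y$, respectively. As $x$ and $y$ are
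density points, the set of those $z$ for which one of these points misses $A$ has measure
$o(\varepsilon^d)$, uniformly in $w$. Thus for every such $w$ there is a set of $z$ of
positive measure for which both points lie in $A$. By Fubini's theorem almost all of
these $w$ belong to $A$, whence $w_0\in A^+$. The proof for $A^-$ is the same.
\end{proof}

Let $B$ be an open ball of diameter $1$. The disjoint sets $A^+\cap B$ and $A^-\cap B$
are convex and cover almost all of $B$. So either $u$ is constant on $B$, or a hyperplane
cuts $B$ into a part where $u=1$ and a part where $u=-1$, always up to null sets.

Let $\Sigma$ be the closed set of points near which $u$ is not essentially constant. We
have shown that each $\Sigma\cap B$ is empty or the intersection of $B$ with one
hyperplane. As hyperplanes are connected, $\Sigma$ is a union of hyperplanes. No two of
them meet the same ball $B$, so they are parallel and the gaps between them are at least
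$1$. The function $u$ changes its sign at each of them. Since $A$ is periodic and $p=1$,
the sequence of gaps is periodic with mean $1$. Therefore all gaps equal $1$.
\end{proof}

We shall use Jacobi's triple product identity in the following form.

\begin{fact}\label{f:jacobi}
Let $q\in(0,1)$, $\Theta=\sum_{j\in\ZZ}q^{j^2}$, and $a_n=4q^{2n-1}/(1+q^{2n-1})^2$. Then
\[
  \frac1\Theta\sum_{j\in\ZZ}q^{j^2}\cos(jx)=\prod_{n\ge1}\bigl(1-a_n\sin^2(x/2)\bigr)
  =\EE\cos^{2N}(x/2)\,,
\]
where $N$ is the number of successes in independent trials with success probabilities
$a_1,a_2,\ldots$
\end{fact}

\begin{proof}
By Jacobi's identity the sum equals
$\prod_n(1-q^{2n})(1+2q^{2n-1}\cos x+q^{4n-2})$. Divide this by its value at $x=0$, and
note that $1-a_n\sin^2(x/2)=(1-a_n)+a_n\cos^2(x/2)$.
\end{proof}

The numbers $a_n$ lie in $(0,1)$ and are summable. So $N$ takes every nonnegative integer
value with positive probability, and its generating function is entire. For $n\ge1$ and
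$r\in[0,1]$ we set
\[
  h_n(r)=\sin(\pi r/2)\cos^{2n-1}(\pi r/2)\,.
\]
The minorant of the Gaussian in the next lemma is the one constructed by Carneiro,
Littmann, and Vaaler~\cite{CLV}. We need a particular expansion of its Fourier transform,
and thus we give a full proof.

\begin{lemma}\label{lem:minorant}
For every $\tau>0$ there are numbers $b_n>0$ such that $w=\sum_{n\ge1}b_nh_n$ is
integrable on $[0,1]$ and
\[
  \int_0^1w(r)\cos(yr)\,\dd r\le e^{-\tau y^2/2}
\]
for all real $y$, with equality at the odd multiples of $\pi$.
\end{lemma}

\begin{proof}
For $s>0$ and $r\in[0,1]$ put
\[
  F_s(r)=\sum_{j\in\ZZ}e^{-j^2\pi^2s/2}\cos(j\pi r)\,,\qquad
  g_s(r)=-\tfrac12F_s'(r)\,,\qquad \ell(s)=\int_0^1g_s(r)\,\dd r\,.
\]
By Fact~\ref{f:jacobi}, $F_s$ is a power series in $\cos^2(\pi r/2)$ with positive
coefficients. Hence $g_s$ is a series in $h_1,h_2,\dots$ with positive coefficients.
Moreover, $\ell(s)$ is the sum of $e^{-j^2\pi^2s/2}$ over all odd $j\in\ZZ$, so that
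$0<\ell(s)=O(s^{-1/2})$. It follows that
\[
  w_\tau(r)=2\int_0^\tau\ell(\tau-s)g_s(r)\,\dd s
\]
is integrable and has the required form. For each $y$ the function
$W(\tau)=\int_0^1w_\tau(r)\cos(yr)\,\dd r$ is bounded and continuous on $(0,\infty)$.

Let us compute Laplace transforms, writing
$\cL\phi=\int_0^\infty e^{-\mu^2s/2}\phi(s)\,\dd s$ for $\mu>0$. A standard Fourier
expansion gives
\[
  \cL F(r)=\sum_{j\in\ZZ}\frac{2\cos(j\pi r)}{\mu^2+j^2\pi^2}
  =\frac{2\cosh(\mu(1-r))}{\mu\sinh\mu}\,.
\]
Since $g_s\ge0$, Tonelli's theorem shows that for almost all $r$ we have
\[
  \cL g(r)=\frac{\sinh(\mu(1-r))}{\sinh\mu}\,,\qquad
  \cL\ell=\frac{\tanh(\mu/2)}\mu\,,\qquad
  \cL w(r)=\frac{\sinh(\mu(1-r))}{\mu\cosh^2(\mu/2)}\,.
\]
Together with
$\int_0^1\sinh(\mu(1-r))\cos(yr)\,\dd r=\mu(\cosh\mu-\cos y)/(\mu^2+y^2)$ this yields
\begin{equation}\label{eq:LW}
  \cL W=\frac2{\mu^2+y^2}\biggl(1-\frac{\cos^2(y/2)}{\cosh^2(\mu/2)}\biggr)\,.
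\end{equation}

Let $\sigma$ be a sum of independent exponential random variables, one with mean
$2/(j^2\pi^2)$ for each odd $j\in\ZZ$. Then $\sigma$ is almost surely finite and has no
atoms, and the product formula for $\cosh$ gives
$\EE\,e^{-\mu^2\sigma/2}=\cosh^{-2}(\mu/2)$. The transform of $e^{-\tau y^2/2}$ is
$2/(\mu^2+y^2)$. So by~\eqref{eq:LW} the two sides of
\[
  e^{-\tau y^2/2}-W(\tau)
  =\cos^2(y/2)\;\EE\bigl[e^{-(\tau-\sigma)y^2/2};\,\sigma\le\tau\bigr]
\]
have the same Laplace transform. Both are bounded and continuous in $\tau$, and therefore
they agree. The right side is nonnegative and vanishes at the odd multiples of $\pi$.
\end{proof}

\section{The proof}\label{sec:proof}

The idea is easiest to see for the Coulomb weight in space. If $d=3$,
then~\eqref{eq:fourier} gives $\bar c(r)=\sum_\xi m(\xi)\sin(r|\xi|)/(r|\xi|)$. Scaling
$A$ so that $p=1$, and using Lemma~\ref{lem:lip}, we find
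\[
  2C(A)\ge\sum_{\xi\ne0}m(\xi)\frac{1-\cos|\xi|}{|\xi|^2}
  =\int_0^1r\,\bar c(r)\,\dd r\ge\int_0^1r(1-r)\,\dd r=\frac16\,.
\]
This already proves the inequality in Theorem~\ref{thm:OK} for $d\le3$.

In general we work with the bounded continuous function
\[
  \psi(r)=\sum_\xi m(\xi)\cos(r|\xi|)\,.
\]
For $d=3$ we have $\psi=\bar c+r\bar c'$, and hence $\psi(r)\ge1-2pr$ for all $r\ge0$. In
dimension seven we can still prove an averaged form of this estimate.

\begin{lemma}\label{lem:wave}
If $d=7$ and $n\ge1$, then
\[
  \int_0^1\psi(r)h_n(r)\,\dd r\ge\int_0^1(1-2pr)h_n(r)\,\dd r\,.
\]
Equality can hold only if $\bar c(1)=1-2\kappa_7p$.
\end{lemma}

\begin{proof}
By~\eqref{eq:fourier} we have $\bar c(r)=\sum_\xi m(\xi)\Omega(r|\xi|)$, where
\begin{align*}
  \Omega(y)=\EE\cos(y\omega_1)&=\frac{15\bigl((3-y^2)\sin y-3y\cos y\bigr)}{y^5}\\
  &=\sum_{j\ge0}\frac{15(-1)^jy^{2j}}{(2j)!\,(2j+1)(2j+3)(2j+5)}\,.
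\end{align*}
The closed formula shows that $y^j\Omega^{(j)}(y)$ is bounded for $j\le3$. So the series
for $\bar c$ may be differentiated three times on $(0,\infty)$, and the functions
$r^j\bar c^{(j)}(r)$ with $j\le 3$ are bounded and continuous. The operator
\[
  \mathcal D\phi=r^3\phi'''+12r^2\phi''+33r\phi'+15\phi
\]
multiplies $r^j$ by $(j+1)(j+3)(j+5)$. Therefore $\mathcal D\,\Omega(ry)=15\cos(ry)$ and
$\mathcal D\bar c=15\psi$. Consequently the function
\[
  \delta(r)=\bar c(r)-1+\tfrac58pr
  \qquad\text{satisfies}\qquad
  \mathcal D\delta=15\bigl(\psi(r)-1+2pr\bigr)\,.
\]
As $2\kappa_7=\frac58$, Lemma~\ref{lem:lip} tells us that $\delta(0)=0$ and that $\delta'$
is nonnegative and bounded.

Write $h=h_n$ and integrate by parts. Since $h(1)=0$, and all boundary terms at $0$
vanish, we obtain
\begin{equation}\label{eq:parts}
  \int_0^1h\,\mathcal D\delta
  =-h'(1)\delta'(1)
  +\int_0^1\biggl(r\bigl(r^2h''-6rh'+15h\bigr)+15\int_r^1h\biggr)\delta'(r)\,\dd r\,.
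\end{equation}
The first term is nonnegative, because $h'(1)\le0$. For $r\in(0,1)$ put $\varphi=\pi r/2$
and $k=2n-1$. Then
\[
  \frac{rh'}h=\varphi\cot\varphi-k\varphi\tan\varphi\le1-k\varphi^2
\]
and
\[
  \frac{r^2h''}h=\varphi^2\bigl(k(k-1)\tan^2\varphi-3k-1\bigr)\ge-(3k+1)\varphi^2\,,
\]
whence $r^2h''-6rh'+15h\ge\bigl(9+(3k-1)\varphi^2\bigr)h>0$. So the right side
of~\eqref{eq:parts} is nonnegative, as desired. If it vanishes, then $\delta'=0$ on
$(0,1)$ and thus $\delta(1)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
Replacing $A$ by $A\times\RR^{7-d}$ changes neither $p$ nor $G_\tau$, and this product is
striped if and only if $A$ is. So we may assume $d=7$. By scaling we may also assume
$t=1$. Let $w=\sum_nb_nh_n$ be provided by Lemma~\ref{lem:minorant}. That lemma,
Lemma~\ref{lem:wave}, and $p\le1$ give, in this order,
\begin{equation}\label{eq:chain}
  G_\tau(A)\ge\int_0^1w(r)\psi(r)\,\dd r\ge\int_0^1w(r)(1-2pr)\,\dd r
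  \ge\int_0^1w(r)(1-2r)\,\dd r\,.
\end{equation}

Suppose that $A$ is striped with width $1$ and normal vector $e$. Then $u$ depends only
on $x\cdot e$, and $u(x+e)=-u(x)$. So $m$ is supported on the odd multiples of $\pi e$,
and the first inequality is an equality. Furthermore, $\psi(r)=c_A(re)=1-2r$ on $[0,1]$.
Hence the last integral in~\eqref{eq:chain} equals $G_\tau(S_1)$.

Conversely, if equality holds throughout~\eqref{eq:chain}, then $p=1$, and
Lemma~\ref{lem:wave} yields $\bar c(1)=1-2\kappa_7$. By Lemma~\ref{lem:rigid} the set $A$
is striped with width $1$.
\end{proof}

\section{Colourings of the grid}\label{sec:grid}

On $\ZZ^d$ we cannot average over all directions. Instead we bound the energy from below
by a sum of one-dimensional energies along the coordinate axes. Decompositions of this
kind also underlie~\cite{GR,DR19}. Ours comes from a convexity argument in Fourier space.

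Fix an integer $t\ge2$ and reals $a>0$ and $\theta\in(0,1)$. Let $\Theta$, $a_n$, and $N$
be given by Fact~\ref{f:jacobi} for $q=e^{-a}$, and put
\[
  \Gamma(s)=\prod_{n\ge1}\max\{1-a_ns,0\}\qquad\text{for } s\ge0\,.
\]
Products of nonnegative, nonincreasing, convex functions again have these three
properties. So $\Gamma$ is convex. On $[0,1]$ it is smooth and positive.

Let $(X_n)$ be a symmetric random walk with steps $\pm\frac12$ that starts at $0$ and is
independent of $N$. Throughout we use the substitution $s=\sin^2(x/2)$.
Fact~\ref{f:jacobi} says that
\[
  \PP(X_{2N}=j)=e^{-aj^2}/\Theta\quad\text{for } j\in\ZZ\,,
  \qquad\text{and}\qquad \EE\cos(xX_{2N})=\Gamma(s)\,.
\]
Run the walk until it is at distance $t/2$ from $0$, and then until it is at distance
$t/2$ from the point reached. Let $\sigma$ be the total number of steps. Each stage takes
a number of steps congruent to $t$ modulo $2$, so $\sigma$ is even. By symmetry and the
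strong Markov property, $X_\sigma$ is independent of $\sigma$ and has the characteristic
function $\cos^2(tx/2)$. Set $\beta=\PP(\sigma=2N)>0$ and
\[
  w(j)=\PP(X_{2N}=j,\ \sigma>2N)+\theta\,\PP(X_{2N}=j,\ \sigma=2N)\,.
\]
This function is even, nonnegative, and supported on the integers in $[-t,t]$, and
$w(t)=\theta\beta/4$. In terms of the Chebyshev polynomials $T_j$ we define
\[
  P(s)=\sum_jw(j)\cos(jx)=\sum_jw(j)\,T_{|j|}(1-2s)\,.
\]
Another application of the strong Markov property shows that, for $s\in[0,1]$,
\begin{equation}\label{eq:walk}
  \Gamma(s)-P(s)=\cos^2(tx/2)
  \Bigl((1-\theta)\beta+\EE\bigl[(1-s)^{N-\sigma/2};\,\sigma<2N\bigr]\Bigr)\,.
\end{equation}
Thus $P\le\Gamma$ on $[0,1]$, with equality exactly where $e^{itx}=-1$.

\begin{lemma}\label{lem:axes}
For all $s_1,\dots,s_d\in[0,1]$ we have
\[
  \prod_{i=1}^d\Gamma(s_i)\ge P(0)+\sum_{i=1}^d\bigl(P(s_i)-P(0)\bigr)\,.
\]
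The inequality is strict if at least two of the $s_i$ are positive.
\end{lemma}

\begin{proof}
Let $s_\star=\sin^2(\pi/2t)$, which lies in $(0,1)$ because $t\ge2$. By~\eqref{eq:walk}
the functions $P$ and $\Gamma$ have the same value and the same derivative at $s_\star$.
For $2\le j\le t$ all zeros of $T_j'$ are real and at most $\cos(\pi/j)\le\cos(\pi/t)$,
so $T_j$ is convex on $[\cos(\pi/t),1]$. Hence $P$ is convex on $[0,s_\star]$. It follows
that the function $M$ which agrees with $P$ on $[0,s_\star]$ and with $\Gamma$ on
$[s_\star,\infty)$ is convex. It satisfies $M\le\Gamma$ everywhere and $P\le M$ on
$[0,1]$.

For every $n$ we have $\prod_i(1-a_ns_i)\ge\max\{1-a_n\sum_is_i,0\}$, and this is strict
if two of the $s_i$ are positive. Since $M-M(0)$ is convex and vanishes at $0$, it is
superadditive. Altogether,
\[
  \prod_i\Gamma(s_i)\ge\Gamma\Bigl(\sum_is_i\Bigr)\ge M\Bigl(\sum_is_i\Bigr)
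  \ge M(0)+\sum_i\bigl(M(s_i)-M(0)\bigr)\,.
\]
Now use $M(0)=P(0)$ and $M(s_i)\ge P(s_i)$.
\end{proof}

For a periodic colouring $u$ of $\ZZ^d$ we put
\[
  H_a(u)=\Theta^{-d}\sum_{z\in\ZZ^d}e^{-a|z|^2}c_u(z)\,,
  \qquad\text{and we let}\qquad J(a,\theta)=2\sum_j|j|\,w(j)\,.
\]

\begin{prop}\label{prop:grid}
Every periodic colouring $u$ satisfies $J(a,\theta)p(u)+H_a(u)\ge P(0)$. Equality holds
if and only if $u$ is striped with width $t$.
\end{prop}

\begin{proof}
Expand $u$ into finitely many characters $e^{i\xi\cdot x}$ with $\xi\in(\RR/2\pi\ZZ)^d$,
and let $m(\xi)$ be the squared moduli of the coefficients. Then~\eqref{eq:fourier} holds
again. Let $\varrho=\frac12(1-c_u)$ and let $e_1,\dots,e_d$ be the standard basis, so
that $p(u)=\sum_i\varrho(e_i)$ and $\varrho(je_i)\le|j|\varrho(e_i)$. Writing
$s_i=\sin^2(\xi_i/2)$, we deduce from Lemma~\ref{lem:axes} that
\begin{equation}\label{eq:grid}
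  H_a(u)=\sum_\xi m(\xi)\prod_i\Gamma(s_i)
  \ge P(0)-2\sum_i\sum_jw(j)\varrho(je_i)\ge P(0)-J(a,\theta)p(u)\,.
\end{equation}

By Lemma~\ref{lem:axes} and~\eqref{eq:walk}, the first inequality is an equality exactly
when each $\xi$ with $m(\xi)>0$ has a single nonzero coordinate $\xi_i$, and this
coordinate satisfies $e^{it\xi_i}=-1$. Equivalently, $u(x)=\sum_iu_i(x_i)$ for functions
$u_i$ with $u_i(\cdot+t)=-u_i$. Colourings that are striped with width $t$ have this
form. They also satisfy $\varrho(je_i)=|j|\varrho(e_i)$ for $|j|\le t$, and so they give
equality throughout.

Conversely, suppose that equality holds throughout~\eqref{eq:grid}. If two of the
functions $u_i$ were nonconstant, then $u$ would take at least three values. Hence
$u(x)=u_i(x_i)$ for some $i$, and $\varrho(te_i)=1$. As $w(t)>0$, equality in the second
step yields $\varrho(e_i)=1/t$. So $u_i$ changes its sign exactly once in any $t$
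consecutive steps, which means that $u$ is striped with width $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Represent $K$ as in~\eqref{eq:bernstein}. Since $K$ is summable, $\nu$ has no atom at
$0$ and $\int(\Theta^d-1)\,\dd\nu(a)<\infty$. Moreover,
$E_K(u)=\int\bigl(\Theta^dH_a(u)-1\bigr)\,\dd\nu(a)$. Because of
\[
  0<J(a,\theta)\le2t\,\PP(X_{2N}\ne0)=2t(1-\Theta^{-1})\le 2t(1-\Theta^{-d})\,,
\]
the number $J(\theta)=\int\Theta^dJ(a,\theta)\,\dd\nu(a)$ is positive and finite. Each
$J(a,\theta)$ is an affine function of $\theta$ with slope $t\beta>0$. Therefore
$I_t=\{J(\theta)\colon0<\theta<1\}$ is a nonempty open interval.

Let $u_\star$ be striped with width $t$. By Proposition~\ref{prop:grid}, every periodic
$u$ satisfies
\[
  J(a,\theta)\bigl(p(u)-p(u_\star)\bigr)+H_a(u)-H_a(u_\star)\ge0
\]
for all $a>0$, and this is strict unless $u$ is striped with width $t$. We multiply by
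$\Theta^d$ and integrate with respect to $\nu$ to obtain the first assertion. The second
follows from $p(u_\star)=1/t$ and $J(\theta)>0$.
\end{proof}

\section{Concluding remarks}\label{sec:conc}

Indicator functions of balls are not completely monotone, so our results do not contain
those of~\cite{AR}. We do not know whether stripes minimise the measure of the
monochromatic pairs at distance at most $1$ in the plane.

Three further questions remain open. First, our bounds are sharp for stripes only when
both colours have the same width, whereas lamellae are expected to minimise the
Ohta--Kawasaki energy for a whole interval of volume fractions around $\frac12$. Second,
Theorem~\ref{thm:grid} does not determine the ground states for couplings between the
intervals $I_t$, where the optimal width jumps from one integer to the next. Third, we
do not know whether Theorem~\ref{thm:gauss} holds for $d\ge8$. In higher dimensions the
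boundary term in~\eqref{eq:parts} would involve more than one derivative of $\delta$, and
Lemma~\ref{lem:lip} gives no control over its sign.

\begin{thebibliography}{99}

\bibitem{AFM} E.~Acerbi, N.~Fusco, and M.~Morini, \emph{Minimality via second variation
for a nonlocal isoperimetric problem}, Comm. Math. Phys. \textbf{322} (2013), 515--557.

\bibitem{ACO} G.~Alberti, R.~Choksi, and F.~Otto, \emph{Uniform energy distribution for
an isoperimetric problem with long-range interactions}, J. Amer. Math. Soc. \textbf{22}
(2009), 569--605.

\bibitem{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara, \emph{Functions of bounded variation
and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{AR} S.~Antoniuk and Chr.~Reiher, \emph{Sets and partitions minimising small
differences}, arXiv preprint (2024).

\bibitem{CLV} E.~Carneiro, F.~Littmann, and J.~D.~Vaaler, \emph{Gaussian subordination
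for the Beurling--Selberg extremal problem}, Trans. Amer. Math. Soc. \textbf{365} (2013),
3493--3534.

\bibitem{CK} H.~Cohn and A.~Kumar, \emph{Universally optimal distribution of points on
spheres}, J. Amer. Math. Soc. \textbf{20} (2007), 99--148.

\bibitem{DR19} S.~Daneri and E.~Runa, \emph{Exact periodic stripes for minimizers of a
local/nonlocal interaction functional in general dimension}, Arch. Ration. Mech. Anal.
\textbf{231} (2019), 519--589.

\bibitem{DR24} S.~Daneri and E.~Runa, \emph{A rigorous approach to pattern formation for
isotropic isoperimetric problems with competing nonlocal interactions}, arXiv preprint
(2024).

\bibitem{DLR} M.~D\k{e}bski, Z.~Lonc, and P.~Rz\k{a}\.zewski, \emph{Sequences of radius
$k$ for complete bipartite graphs}, arXiv:1711.05091.

\bibitem{FG} D.~Fermi and A.~Giuliani, \emph{Periodic striped states in Ising models with
dipolar interactions}, in: The physics and mathematics of Elliott Lieb, Vol.~I, EMS
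Press, 2022.

\bibitem{Gal} B.~Galerne, \emph{Computation of the perimeter of measurable sets via their
covariogram. Applications to random sets}, Image Anal. Stereol. \textbf{30} (2011),
39--51.

\bibitem{GLL} A.~Giuliani, J.~L.~Lebowitz, and E.~H.~Lieb, \emph{Ising models with
long-range antiferromagnetic and short-range ferromagnetic interactions}, Phys. Rev. B
\textbf{74} (2006), 064420.

\bibitem{GS} A.~Giuliani and R.~Seiringer, \emph{Periodic striped ground states in Ising
models with competing interactions}, Comm. Math. Phys. \textbf{347} (2016), 983--1007.

\bibitem{GR} M.~Goldman and E.~Runa, \emph{On the optimality of stripes in a variational
model with non-local interactions}, Calc. Var. Partial Differential Equations
\textbf{58} (2019), Paper No.~103.

\bibitem{MS} M.~Morini and P.~Sternberg, \emph{Cascade of minimizers for a nonlocal
isoperimetric problem in thin domains}, SIAM J. Math. Anal. \textbf{46} (2014),
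2033--2051.

\bibitem{Mu} S.~M\"uller, \emph{Singular perturbations as a selection criterion for
periodic minimizing sequences}, Calc. Var. Partial Differential Equations \textbf{1}
(1993), 169--204.

\bibitem{OK} T.~Ohta and K.~Kawasaki, \emph{Equilibrium morphology of block copolymer
melts}, Macromolecules \textbf{19} (1986), 2621--2632.

\bibitem{RW} X.~Ren and J.~Wei, \emph{On energy minimizers of the diblock copolymer
problem}, Interfaces Free Bound. \textbf{5} (2003), 193--238.

\bibitem{SA} M.~Seul and D.~Andelman, \emph{Domain shapes and patterns: the phenomenology
of modulated phases}, Science \textbf{267} (1995), 476--483.

\bibitem{ST} P.~Sternberg and I.~Topaloglu, \emph{On the global minimizers of a nonlocal
isoperimetric problem in two dimensions}, Interfaces Free Bound. \textbf{13} (2011),
155--169.

\end{thebibliography}

\end{document}
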